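\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{A uniqueness result for the Lawson surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed minimal surface of the round three-sphere which is close, as a varifold, to two distinct great spheres is either a pair of great spheres or a Lawson surface $\xi_{g,1}$. No symmetry and no bound on the genus is assumed. In particular, two great spheres can be desingularized only if they are orthogonal.
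\end{abstract}

\noindent 2020 \emph{Mathematics Subject Classification.} 53A10, 53C42.

\section*{Introduction}

A surface $\Sigma$ immersed in the unit sphere $\Sp^3\subset\R^4$ is minimal if its position vector satisfies
\begin{equation*}
\Delta_\Sigma X+2X=0. \tag{MS}\label{MS}
\end{equation*}
By a closed minimal surface we mean a compact immersed solution without boundary. It need not be connected, orientable or embedded.

The simplest solutions are the great spheres. For each genus $g$, H.~B.~Lawson \cite{La} constructed an embedded solution $\xi_{g,1}$. When $g\to\infty$, these surfaces converge to two orthogonal great spheres. Their handles are evenly spaced along the common circle and, after dilation, converge to a singly periodic Scherk surface.

Scherk surfaces exist for every angle between their wings. So what happens when the two spheres are not orthogonal? And when they are, can the handles be arranged in some other way? More precisely, are the Lawson surfaces the only minimal desingularizations of two great spheres? This uniqueness problem goes back to N.~Kapouleas \cite[Section 4]{Ka1}.

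Several related results are known. N.~Kapouleas and D.~Wiygul prove in \cite{KW1} that, for each fixed $g\ge2$, all Jacobi fields of $\xi_{g,1}$ come from rotations, so that $\xi_{g,1}$ is isolated in the $C^1$ topology. In \cite{KW2}, they characterize the Lawson surfaces by their genus and their symmetries. In $\R^3$, W.~Meeks and M.~Wolf \cite{MW} show that the Scherk surfaces are the only periodic desingularizations of two planes, and Y.~Bi \cite{Bi} has recently removed the periodicity. We use Bi's theorem as a tool. It describes a surface near one handle, but it does not compare distant handles, select an angle, or give an exact congruence.

The answer is given by Theorem \ref{T1}, our main result. If closed minimal surfaces converge as varifolds to two distinct great spheres, each with multiplicity one, then all but finitely many of them are pairs of great spheres or Lawson surfaces.

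The method resembles L.~Mazet's proof of a non-existence theorem for minimal graphs over sectors \cite[Lemme 3]{Ma}. He dilates the graph so as to keep in view the points where the desired property fails. The conjugate function, that is, the flux, restricts the possible limits, and a result on the exact model excludes those that remain. We use a similar scheme twice, with the fluxes of the rotations of $\Sp^3$ in place of the conjugate function (for such fluxes, see \cite{KKS}).

\medskip

The first section deals with the models. Its main result is Proposition \ref{P3}, on the Jacobi fields of the orthogonal Scherk surface.

The second section proves Theorem \ref{T1}. A first dilation shows that the spheres are orthogonal and that all the handles have almost the same size. A second one, applied to the difference with a Lawson surface, shows that this difference is zero.

The third section extends the result to surfaces of large genus with area at most slightly above $8\pi$.

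\medskip

We write the points of $\Sp^3\subset\C\times\C$ as
$$X=(X',X'')=(\sin\rho\,e^{i\theta},\cos\rho\,e^{it}),\qquad 0\le\rho\le\pi/2.$$
We put $\Gamma=\{\rho=0\}$ and denote by $\iota$ the rotation $\theta\mapsto\theta+\pi$. In $\R^3$ we use cylindrical coordinates $(r,\theta,z)$. The unit normal of a surface is $N$, and $N_t,N_\theta,N_z,\dots$ are its components along the unit coordinate directions. For $0<\beta<\pi/2$ we set
$$(\theta_1,\theta_2,\theta_3,\theta_4)=(\beta,\pi-\beta,\pi+\beta,2\pi-\beta),\qquad \nu_k=ie^{i\theta_k}.$$
The four sets $\{\theta=\theta_k\}$ form a pair of great spheres $\cC(\beta)$ in $\Sp^3$, and a pair of planes $\cP(\beta)$ in $\R^3$. We fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and a function $\psi\in C_c^\infty(\R)$ with integral $1$. The positive constants $C,c$ never depend on the index $n$ of a sequence.

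\section{Some model cases}

\subsection{Preliminaries}

We use the monotonicity formula, the constancy theorem, and Allard's compactness and regularity theorems \cite{Al,Si}. In particular, varifold convergence of minimal surfaces implies local Hausdorff convergence, and it is smooth and one-sheeted near points where the limit has density one.

We also use Theorem 1.1 of \cite{Bi}: \emph{a connected properly embedded minimal surface of $\R^3$, without boundary and with density two at infinity, is a catenoid or a singly periodic Scherk surface.}

\begin{prop}\label{P1}
Let $(\Sigma_n)$ be closed minimal surfaces whose areas satisfy $\limsup|\Sigma_n|\le8\pi$.
\begin{enumerate}
\item The area of $\Sigma_n$ in a ball of radius $h$ is at most $Ch^2$. If $p_n\in\Sp^3$ and $h_n\to0$, a nonzero varifold limit of $(\Sigma_n-p_n)/h_n$ is a plane, a sum of two planes, a catenoid or a singly periodic Scherk surface.
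\item If the Euler characteristic of $\Sigma_n$ tends to $-\infty$, every varifold limit of $(\Sigma_n)$ is a sum of two great spheres, possibly equal.
\end{enumerate}
\end{prop}

\begin{proof}
The cone over $\Sigma_n$ is stationary in $\R^4$, so its density ratios are at most $|\Sigma_n|/4\pi$. This gives the area bound. If $V$ is a limit of dilations, the dilated cones converge to $V\times\R$, so the density of $V$ at infinity is at most $2$. The tangent cones of $V$, at a point or at infinity, are again limits of dilations.

Suppose first that $V$ is a sum of half-planes with a common edge. There are at most four, and their conormals add up to zero. If there were three, a circle around the edge would cross the closed surface $\Sigma_n$ exactly three times, which is impossible. So $V$ is a plane or a sum of two planes.

Suppose next that $V$ is a cone. By the first case, its density away from the vertex is $1$ or $2$. If the value $2$ occurs, the monotonicity formula makes $V$ invariant along a line, and the first case applies. Otherwise its link is a smooth embedded geodesic of multiplicity one, and $V$ is a plane.

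In general, the densities of $V$ are therefore $1$ or $2$. If some point has density $2$, then $V$ is a cone. Otherwise $V$ is smooth and properly embedded. Its components of density one at infinity are planes, and Bi's theorem covers the remaining case.

In the second statement the convergence cannot be smooth, so the limit has a point $p$ of density $2$. By monotonicity, the cone over the limit is invariant along $\R p$. It thus equals its tangent cone at $p$, which is a sum of two hyperplanes.
\end{proof}

We shall describe surfaces by their angle $\theta$. Let $H$ be the hemisphere with metric $d\rho^2+\cos^2\rho\,dt^2$ and pole $\{\rho=\pi/2\}$. The function $s=\sin\rho$ satisfies $\Delta s+2s=0$. The \emph{graph} of $u$ over $\{\theta=\theta_k\}$ is the surface $\theta=\theta_k+u/s$. Put
$$P=s\nabla(u/s),\qquad W=\sqrt{1+|P|^2}.$$
The area element of the graph is $W$ times that of $H$, and its normal is $(s^{-1}\partial_\theta-P)/W$. It is minimal when $\Div(sP/W)=0$, that is,
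\begin{equation}\label{graph}
\Delta u+2u=\cN(u):=s^{-1}\Div\big(s(1-W^{-1})P\big).
\end{equation}
We also have $W(1-N_t^2)=1+Q(P)$, where $Q(P)=W-1-P_t^2/W$ vanishes to second order at $P=0$.

Let $\Sigma$ be a closed minimal surface. The divergence along $\Sigma$ of the Lipschitz field $\Phi(t)\partial_t$ is $\Phi'(t)(1-N_t^2)$. So there is a number $T(\Sigma)$, the flux of $\partial_t$, such that
$$\int_\Sigma F(t)(1-N_t^2)=T(\Sigma)\int_0^{2\pi}F\,dt$$
for all smooth periodic $F$. Suppose that $\Sigma\cap\{\rho\ge Rh\}$ consists of four graphs, and take $F=\psi((t-t_*)/h)$ and $\chi_R=\chi(\rho/Rh)$. For small $h$ we obtain
\begin{equation}\label{flux}
\begin{split}
\frac{T(\Sigma)-4}{h}={}&\frac1{h^2}\int_\Sigma F\chi_R(1-N_t^2)-\frac4h\int_0^{\pi/2}\chi_R\cos\rho\,d\rho\\
&+\frac1{h^2}\sum_{k=1}^4\int_HF(1-\chi_R)Q(P_k).
\end{split}
\end{equation}
The point is that the left side does not depend on $t_*$.

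Finally we recall some properties of $\xi=\xi_{m-1,1}$, suitably placed \cite{La,KW1}. It is invariant under $\iota$. It contains the arcs
$$\{\theta=\pi/4+k\pi/2,\ t=j\pi/m\},\qquad j,k\in\mathbb Z,$$
and meets $\Gamma$ only at the $2m$ points $t=j\pi/m$. Its area is less than $8\pi$ \cite{Ku}. Since the arcs become dense in $\cC(\pi/4)$, Proposition \ref{P1} shows that $\xi_{m-1,1}\to\cC(\pi/4)$ as $m\to\infty$.

\subsection{The case of the Scherk surfaces}

The singly periodic Scherk surfaces are, up to similarity, the surfaces
$$\cS(\beta):\qquad\cos^2\beta\,\cosh\frac{x}{\cos\beta}-\sin^2\beta\,\cosh\frac{y}{\sin\beta}=\sin z.$$
Those with tangent cone $\cP(\beta)$ at infinity are the surfaces $\lambda\cS(\beta)+w$, with $\lambda>0$ and $w\in\R^3$. We allow $\lambda=0$ by setting $0\,\cS(\beta)=\cP(\beta)$. We define
$$\sigma(\beta)=\sin2\beta\,\log\cot\beta,\qquad
J_R(S)=\int_S\psi(z)\chi(r/R)(1-N_z^2)-4R\int_0^\infty\chi.$$
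The function $\sigma$ vanishes only at $\pi/4$, and $\sigma'(\pi/4)=-2$.

\begin{prop}\label{P2}
Let $S=\lambda\cS(\beta)+w$. Outside a cylinder, $S$ consists of four wings $\theta=\theta_k+V_k(r,z)/r$, where
$$|V_k-b_k|+r|\nabla V_k|\le Cr^{-2},\qquad b_k=w\cdot\nu_k+(-1)^{k+1}\lambda\sigma(\beta).$$
For fixed $\lambda$ and $\beta$, this is uniform while the horizontal part of $w$ stays bounded. Moreover there is $\tau(\beta)<0$ such that
$$\lim_{R\to\infty}J_R(S)=\lambda\tau(\beta),$$
and for $\lambda>0$ this limit may be differentiated in $\lambda$.
\end{prop}

\begin{proof}
For $x,y$ large and positive, the equation of $\cS(\beta)$ gives
\begin{equation}\label{wing}
-x\sin\beta+y\cos\beta=\sigma(\beta)+O(e^{-cr}).
\end{equation}
The same decay holds for the derivatives of the remainder, including those in $\beta$. The other wings are obtained by reflection. Thus $V_k$ equals $r\arcsin(b_k/r)$ up to exponentially small terms, which proves the first statement.

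The second is immediate for $\lambda=0$, so let $\lambda>0$. By the coarea formula, the first term of $J_R$ is $\int\psi F_R\,dz$, where $F_R(z)$ is the integral of $\chi(r/R)|\nabla z|$ on the level curve of height $z$. The function $z$ is harmonic on $S$ and $N_z$ decays exponentially, so the oscillation of $F_R$ tends to $0$. We may therefore replace $F_R$ by its mean
$$\frac1{2\pi\lambda}\int_{S_0}\chi(r/R)(1-N_z^2),$$
where $S_0$ is one period of $S$. The first variation formula for the field $\chi(r/R)(x,y,0)$ gives
$$\frac1{2\pi\lambda}\int_{S_0}\chi(r/R)(1+N_z^2)
=-\frac1{2\pi\lambda}\int_{S_0}\frac rR\chi'(r/R)|\nabla r|^2=4R\int_0^\infty\chi+O(1/R).$$
Hence $J_R(S)\to-\frac1{\pi\lambda}\int_{S_0}N_z^2$. By scaling, this is $\lambda\tau(\beta)$ with $\tau(\beta)<0$.

For $R'>R$, the difference $J_{R'}-J_R$ is the sum over the wings of the integrals of $\psi(z)(\chi(r/R')-\chi(r/R))Q(P)$, where $P=r\nabla(V_k/r)$. Both $P$ and $\partial_\lambda P$ are $O(1/r)$ on the support of $\psi$. So $\partial_\lambda(J_{R'}-J_R)=O(1/R)$, locally uniformly in $\lambda$.
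\end{proof}

\subsection{The case of the right angle}

We write $\cS=\cS(\pi/4)$. A Jacobi field is a solution of $\Delta Z+|A|^2Z=0$, where $A$ is the second fundamental form. The fields below are not assumed to be periodic.

\begin{prop}\label{P3}
Let $Z$ be a Jacobi field on $\cS$ such that $Z-f(z)N_z$ is bounded for some Lipschitz function $f$. Then $Z=\mu\,X\cdot N+w\cdot N$ for some $\mu\in\R$ and $w\in\R^3$.
\end{prop}

\begin{proof}
Assume first that $Z$ is bounded. We show that $Z=w\cdot N$. Let $\eta$ be equal to $1$ for $|X|\le R$, to $2-\log|X|/\log R$ for $R\le|X|\le R^2$, and to $0$ beyond. Since the area growth is quadratic, $\int|\nabla\eta|^2\to0$ as $R\to\infty$. We split $Z$ according to its parities in $x$ and $y$.

If $Z$ is odd in $x$, we argue as in \cite{BCN}. The function $N_x$ vanishes only on $\{x=0\}$, and to first order. So $Z/N_x$ is smooth and $\Div(N_x^2\nabla(Z/N_x))=0$. It follows that
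$$\int\eta^2N_x^2|\nabla(Z/N_x)|^2\le4\int Z^2|\nabla\eta|^2\to0,$$
and $Z$ is a multiple of $N_x$. Likewise a field which is odd in $y$ is a multiple of $N_y$.

If $Z$ is even in $x$ and $y$, we cut $\cS$ along its horizontal planes of symmetry, in the spirit of \cite{MR}. The Gauss map identifies $\cS\cap\{|z-j\pi|\le\pi/2\}$ conformally with a closed hemisphere $H_j$ minus four boundary points. The index form becomes
$$I_j(v)=\int_{H_j}|\nabla v|^2-2v^2.$$
Interior estimates give $|\nabla Z|\le C/(1+r)$ on $\cS$, so $Z$ has finite energy on $H_j$. Green's formula for $Z$ and $N_z$ gives $\int_{\partial H_j}Z=0$.

Let $v$ be even in $x$ and $y$, and write $v=v^\circ+\kappa|N_z|$ with $\int_{H_j}v^\circ=0$. The even extension of $v^\circ$ to the sphere is orthogonal to the harmonics of degree $0$ and $1$, so $\int|\nabla v^\circ|^2\ge6\int(v^\circ)^2$. Integrating by parts, we get
\begin{equation}\label{index}
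I_j(v)=I_j(v^\circ)-2\kappa\int_{\partial H_j}v\ \ge\ \frac23\int_{H_j}|\nabla v^\circ|^2-4\sup|v|\,\Big|\int_{\partial H_j}v\Big|.
\end{equation}

Put $D_j=\int_{H_j}|\nabla Z^\circ|^2$, and let $e_j$ be the Lipschitz constant of $\eta$ on the slab $\{|z-j\pi|\le\pi/2\}$. Then $\sum e_j\le C$, and $\max e_j\to0$ as $R\to\infty$. On $\partial H_j$ we have $Z=Z^\circ$, and $r$ is square integrable for the spherical length. The trace inequality thus gives
$$\Big|\int_{\partial H_j}\eta Z\Big|=\Big|\int_{\partial H_j}\big(\eta-\eta(0,0,j\pi)\big)Z\Big|\le Ce_j\min(1,\sqrt{D_j}).$$
Since $\sum_jI_j(\eta Z)=\int Z^2|\nabla\eta|^2\to0$, inequality \eqref{index} and Fatou's lemma yield
$$\sum_jD_j\le C\liminf_{R\to\infty}\sum_je_j\min(1,\sqrt{D_j}).$$
The right side is finite, so $D_j\to0$ as $|j|\to\infty$. But then the right side is zero. Hence $Z$ is a multiple of $N_z$ on one slab, and on all of $\cS$ by analyticity.

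In the general case, let $L$ be the translation by $(0,0,2\pi)$. The field $Z\circ L-Z$ is bounded, so it equals $w'\cdot N$ for some $w'$. Then $Z\circ L^j-Z=j\,w'\cdot N$. Letting $r\to\infty$ on each wing, we find $j|w'\cdot\nu_k|\le C$ for all $j$. Thus $w'=(0,0,2\pi\mu)$ for some $\mu$. The field $Z-\mu X\cdot N$ is periodic and bounded, and the first case applies.
\end{proof}

\section{The general result}

We now return to the sphere.

\begin{thm}\label{T1}
Let $0<\beta<\pi/2$, and let $(\Sigma_n)$ be closed minimal surfaces of $\Sp^3$ which converge as varifolds to $\cC(\beta)$, taken with multiplicity one. Then, for $n$ large, $\Sigma_n$ is either a pair of great spheres or congruent to a Lawson surface $\xi_{g_n,1}$. If $\beta\ne\pi/4$, only the first case occurs.
\end{thm}

\begin{proof}
Assume that no $\Sigma_n$ is a pair of great spheres. It is enough to prove that $\beta=\pi/4$ and that some subsequence consists of Lawson surfaces. We pass freely to subsequences, and often omit the index $n$.

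We first fix the position of $\Sigma$. For $\cC(\beta)$, the matrix $\int X\otimes X$ equals $\frac{4\pi}3(2\,\mathrm{Id}-\nu_1\otimes\nu_1-\nu_2\otimes\nu_2)$, and its top eigenspace is $\{0\}\times\C$. After rotations tending to the identity, this plane is invariant under the corresponding matrix of $\Sigma$. Together with \eqref{MS}, this gives
\begin{equation}\label{moments}
\int_\Sigma X'=0,\qquad\int_\Sigma(p\cdot X)X'=0\quad\text{for all }p\in\Gamma.
\end{equation}
The surface $\Sigma$ crosses the circle $\{\rho=\pi/2\}$ at four points. After a small rotation in $\theta$, two of them have angles $\beta_n$ and $\pi-\beta_n$, with $\beta_n\to\beta$. We put
$$h=\max_{X\in\Sigma}\dist(X,\cC(\beta_n)).$$
Then $h>0$ and $h\to0$.

Consider a ball of radius $c\rho$ centered at a point of $\cC(\beta_n)$ at distance $\rho\ge\Lambda h$ from $\Gamma$. If $\Lambda$ is a large constant, compactness and the constancy theorem show that the area ratio of $\Sigma$ in this ball is close to an integer. This integer is a locally constant function of the center, and it is $1$ near the poles. By Allard's theorem and interior estimates, $\Sigma\cap\{\rho\ge\Lambda h\}$ consists of four graphs over the hemispheres of $\cC(\beta_n)$, with
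\begin{equation}\label{G}
|\nabla^ju_k|\le C_j\,h\rho^{-j}\qquad(j\ge0).
\end{equation}
The functions $u_1$ and $u_2$ vanish at the pole.

The following lemma will be used for both dilations. It remains valid if we increase $\Lambda$ or replace $h$ by a comparable scale.

\begin{lem}\label{L1}
Let $\epsilon=\epsilon_n\in(0,1]$, and let $M=M_n$ be surfaces invariant under $\iota$. Assume the following.
\begin{itemize}
\item[(a)] $M\cap\{\rho\ge\Lambda h\}$ consists of four graphs over the hemispheres of $\cC(\beta_n)$. Their functions $\tilde u_k$ satisfy \eqref{G} and vanish at the pole, and $v_k=(u_k-\tilde u_k)/(\epsilon h)$ satisfies
$$|v_k|+\rho|\nabla v_k|+\rho^2|\nabla^2v_k|\le C,\qquad|\Delta v_k+2v_k|\le Ch\rho^{-3}.$$
\item[(b)] Either $\epsilon=1$ and $M=\cC(\beta_n)$, or there is a diffeomorphism from $M\cap\{\rho\le\Lambda h\}$ onto $\Sigma\cap\{\rho\le\Lambda h\}$ which moves points by $O(\epsilon h)$ and normals by $O(\epsilon)$, and has Jacobian $1+O(\epsilon)$.
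\item[(c)] There are constants $\gamma$ and $C$ with the following property. For every sequence $(t_n)$ and every subsequential limit $(V_k)$ of the functions $v_k(hr,t_n+hz)$, there are numbers $b_k$ such that
$$|V_k-b_k|+r|\partial_rV_k|\le C\frac{1+|z|}{r^2},\qquad b_1+b_3=-(b_2+b_4)=\gamma.$$
\end{itemize}
Then $\gamma=0$, all the numbers $b_k$ vanish, and
\begin{equation}\label{far}
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{\rho\ge Rh}|v_k|=0.
\end{equation}
\end{lem}

\begin{proof}
Put $v=v_1+v_3$. Green's formula for $v$ and $s$ on $\{\rho\ge Rh\}$ gives
$$\cos(Rh)\int_{\rho=Rh}(v\cos\rho-s\,\partial_\rho v)\,dt=\int_{\rho\ge Rh}s(\Delta v+2v)=O(1/R).$$
By (c), the integrand on the left is $\gamma+O(R^{-2})+o(1)$, uniformly in $t$. Hence $\gamma=0$.

To find the $b_k$, we use a weighted form of the monotonicity formula. Let $p=(0,e^{it_n})$, $\ell=p\cdot X$ and $d=|X-p|=\sqrt{2-2\ell}$. Put
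$$K(\ell)=(Rh)^{-2}\chi\big(d^2/(Rh)^2\big),\qquad K_0(\ell)=K(\ell)-\kappa\ell,$$
where the bounded constant $\kappa$ is chosen so that $\int_{-1}^1\ell K_0\,d\ell=0$. Define
$$q(\ell)=(1-\ell^2)^{-2}\int_{-1}^\ell(1-y^2)K_0'(y)\,dy.$$
The integral vanishes for $\ell=1$, so $q$ is smooth on $[-1,1]$. Integrating from $1$ when $d\le2Rh$, and from $-1$ otherwise, we get $|q|\le C(d+Rh)^{-4}$.

If $F''=q$, the derivative of $(1-\ell^2)F''-2\ell F'+2F$ is $K_0'$. After adding a constant to $F$, this expression equals $K_0$. On $\Sigma$ we have $|\nabla\ell|^2=1-\ell^2-(p\cdot N)^2$, so
$$(\Delta_\Sigma+2)F(\ell)=K_0-q\,(p\cdot N)^2.$$
We multiply by $X'$ and integrate. By \eqref{MS} and \eqref{moments},
\begin{equation}\label{center}
\int_\Sigma G=0,\qquad G=\big(K-q\,(p\cdot N)^2\big)X'.
\end{equation}
The integral of $G$ over $M$ is also zero, since $G$ is odd under $\iota$. We estimate the difference of the two integrals.

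In the tube $\{\rho\le\Lambda h\}$ we use $p\cdot N=(p-X)\cdot N$. This gives $|G|\le Ch(d+Rh)^{-2}$, and the diffeomorphism in (b) changes $G$ by at most $C\epsilon h(d+Rh)^{-2}$. By the area bound of Proposition \ref{P1}, the tube contributes $O(\epsilon h/R)$ in both cases of (b).

On the graphs, $\ell$ and $d$ depend only on $(\rho,t)$. We have $X'=se^{i\theta_k}e^{iu_k/s}$, $|P|+|\tilde P|\le Ch/\rho$ and $|P-\tilde P|\le C\epsilon h/\rho$. Therefore
\begin{equation}\label{diff}
X'W-\tilde X'\tilde W=\epsilon h\big(v_k\nu_k+O(h/\rho)\big).
\end{equation}
Moreover $p\cdot N=-\nabla\ell\cdot P/W$ and $|\nabla\ell|\le d$. So the two values of $q(p\cdot N)^2X'W$ differ by at most $C\epsilon h^2\rho^{-1}(d+Rh)^{-2}$. The same bound holds for the error in \eqref{diff} multiplied by $K$. Its integral over $\{\rho\ge\Lambda h\}$ is at most
$$C\epsilon h^2\int_{\Lambda h}^{\pi/2}\frac{d\rho}{\rho(\rho+Rh)}\le C\epsilon h\frac{\log R}R.$$
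We have proved that
$$\sum_k\nu_k\int_{\rho\ge\Lambda h}Kv_k=O\Big(\frac{\log R}R\Big).$$
Let $n\to\infty$, then $R\to\infty$. The $V_k$ are bounded and $V_k(Rr,Rz)\to b_k$ for $r>0$, so $\sum b_k\nu_k=0$. Since $\gamma=0$, this reads $2b_1\nu_1+2b_2\nu_2=0$. Thus all the $b_k$ vanish.

It remains to prove \eqref{far}. By (c), we now have $|v_k|\le C/R$ on $\{\rho=Rh\}$ for $n$ large. On $\{Rh\le\rho\le1\}$,
$$|\Delta v_k|\le C(1+h\rho^{-3}),\qquad\Delta\big(2/R-h/\rho+\sqrt\rho\big)\le-2h\rho^{-3}-\tfrac14.$$
The maximum principle gives, in this region,
\begin{equation}\label{barrier}
|v_k|\le C(1/R+\sqrt\rho).
\end{equation}
So a limit of $v_k$ on the open hemisphere solves $\Delta v+2v=0$ and vanishes on the boundary. It is therefore a multiple $c_ks$ of the first Dirichlet eigenfunction. The values at the pole give $c_1=c_2=0$.

Finally $\int_\Sigma X'=\int_MX'=0$, and the tube contributes $O(\epsilon h^2)$ to the difference. By \eqref{diff}, $\sum c_k\nu_k=0$, so $c_3=c_4=0$. Hence $v_k\to0$ on compact subsets of the open hemisphere. With \eqref{barrier}, this proves \eqref{far}.
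\end{proof}

A \emph{dilation limit} of $\Sigma$ is a subsequential limit in the coordinates $(r,\theta,z)=(\rho/h,\theta,(t-t_n)/h)$, for some sequence $(t_n)$.

\begin{lem}\label{L2}
We have $\beta=\pi/4$. Along a subsequence, there is $\lambda>0$ such that every dilation limit is a vertical translate of $\lambda\cS$, and the functions $u_k/h$ satisfy \eqref{far}.
\end{lem}

\begin{proof}
By \eqref{G}, a dilation limit $S$ has tangent cone $\cP(\beta)$ at infinity. By Proposition \ref{P1}, $S=\lambda\cS(\beta)+w$ with $\lambda\ge0$. The horizontal part of $w$ is uniformly bounded, again by \eqref{G}.

The last term of \eqref{flux} is $O(1/R)$, and the first two together converge to $J_R(S)$. So, by Proposition \ref{P2},
$$\frac{T(\Sigma)-4}h\to\lambda\tau(\beta)$$
along the subsequence which defines $S$. We restrict once and for all to such a subsequence for $t_n=0$. Since $\tau(\beta)\ne0$, all dilation limits then have the same $\lambda$.

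We apply Lemma \ref{L1} with $M=\cC(\beta_n)$ and $\epsilon=1$. Hypothesis (a) holds because $|\cN(u_k)|\le Ch^3\rho^{-4}$. Hypothesis (c) holds by Proposition \ref{P2}, with $\gamma=2\lambda\sigma(\beta)$. Thus $\lambda\sigma(\beta)=0$, the vector $w$ is always vertical, and \eqref{far} holds.

If $\lambda=0$, every dilation limit is $\cP(\beta)$. Then $\dist(\cdot,\cC(\beta_n))=o(h)$ on $\Sigma\cap\{\rho\le Rh\}$ for each $R$. By \eqref{far}, the same is true on all of $\Sigma$, which contradicts the definition of $h$. So $\lambda>0$ and $\sigma(\beta)=0$.
\end{proof}

We now build a comparison surface. As in the constructions of \cite{Ka1}, it is a model whose wings have been slightly turned.

The surface $\cS$ crosses its axis orthogonally, at the heights $\pi\mathbb Z$. So consecutive points of $\Sigma\cap\Gamma$ are at distance $(\pi\lambda+o(1))h$. Near them, $\Sigma$ is alternately modeled on $\cS$ and on $\cS+(0,0,\pi)$. Their number is therefore even, say $2m$, and $m\lambda h\to1$. From now on we replace $h$ by $1/m$. After a rotation in $t$, these points are
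$$0=t^0<t^1<\dots<t^{2m}=2\pi,$$
and the dilation limit at points of even index is $\cS$.

The surfaces $\xi=\xi_{m-1,1}$ already satisfy our normalizations, with $\beta_n=\pi/4$. So the same conclusions hold for them, with the points $j\pi h$, after a rotation by $\pi h$ if necessary.

Their wing functions $u^\xi_k$ decay exponentially. Indeed, $\omega=u_k^\xi/s$ solves $\Div(s^2W^{-1}\nabla\omega)=0$ and vanishes on the meridians $t=j\pi h$. Apply the Harnack inequality to $\sup|\omega|\pm\omega$ on a disc of radius $4h$. It shows that $|\omega|$ at the center is at most $1-c$ times its supremum on the disc. Iteration and interior estimates give
\begin{equation}\label{exp}
|\nabla^ju_k^\xi|\le C_jh^{1-j}e^{-c\rho/h}.
\end{equation}

Put
$$\alpha=\beta_n-\pi/4,\qquad\phi_j=t^j-j\pi h,\qquad\delta=h^{-1}\max_j|\phi_{j+1}-\phi_j|.$$
Then $\alpha\to0$, $\delta\to0$ and $\phi_0=\phi_{2m}=0$. We define a smooth periodic function by
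$$\phi\big((j+y)\pi h\big)=\chi(3y)\phi_j+(1-\chi(3y))\phi_{j+1},\qquad0\le y\le1.$$
It satisfies $|\phi|\le C\delta$ and $|\phi^{(j)}|\le C_j\delta h^{1-j}$ for $j\ge1$.

We obtain $M$ from $\xi$ in two steps. First we add $(-1)^{k+1}\alpha(1-\chi(\rho/\Lambda h))$ to the angle $\theta$ on the $k$-th wing. Then we apply the diffeomorphism $t\mapsto t+\chi(2\rho)\phi(t)$. The surface $M$ is invariant under $\iota$ and passes through the points $t^j$ of $\Gamma$. For $\rho\ge2\Lambda h$ it consists of four graphs over $\cC(\beta_n)$, whose functions $\tilde u_k$ vanish at the pole.

Let $\xi^i$ be the image of $\xi$ under the rotation $t\mapsto t+\phi_i$. Where $|t-t^i|\le Ch$ and $\rho\ge2\Lambda h$, we have
\begin{equation}\label{model}
\big|\nabla^j\big(\tilde u_k-u_k^{\xi^i}\big)\big|\le C_j\,\delta h^{1-j}e^{-c\rho/h}.
\end{equation}
For $\rho\le1/2$, this follows from \eqref{exp} and $|\phi-\phi_i|\le C\delta h$. For $\rho\ge1/2$ we use $|\phi|\le C\delta$, and absorb the extra powers of $1/h$ in the exponential.

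We set
\begin{equation}\label{eps}
\epsilon=|\alpha|+\delta+h^{-1}\max_{X\in\Sigma}\dist(X,M).
\end{equation}
The surfaces $\Sigma$ and $M$ have the same dilation limits, and both $u_k/h$ and $\tilde u_k/h$ satisfy \eqref{far}. Hence $\epsilon\to0$. If $\epsilon=0$, then $\Sigma=M=\xi$, which is what we want. So we assume that $\epsilon>0$ for all $n$ and that $\alpha/\epsilon\to a$, and we look for a contradiction.

Let $i=i_n$ be any sequence of even indices. On each ball of radius $Rh$ centered at the point $t^i$ of $\Gamma$, both $\Sigma$ and $M$ are normal graphs over $\xi^i$. After dilation, their functions are $O(\epsilon)$ in every $C^j$ norm. For $M$ this holds by construction. For $\Sigma$ it follows from \eqref{eps} and the Schauder estimates, since $\Sigma$ and $\xi^i$ are minimal.

Divided by $\epsilon$, these functions converge along a subsequence to functions $U$ and $\tilde U$ on $\cS$. The first is a Jacobi field. The second is
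$$\tilde U=f(z)N_z+(-1)^{k+1}a\,(1-\chi(r/\Lambda))\,rN_\theta,\qquad f(z)=\lim\frac{\phi(i\pi h+hz)-\phi_i}{\epsilon h},$$
where the term in $a$ is taken on the $k$-th wing. We have $f(0)=0$, $|f'|\le C$ and $|U-\tilde U|\le1$. Since $\Sigma$ and $M$ meet $\Gamma$ at the same points,
\begin{equation}\label{axis}
U=\tilde U\quad\text{at the points }(0,0,j\pi).
\end{equation}

\begin{lem}\label{L3}
We have $a=0$, and the functions $v_k=(u_k-\tilde u_k)/(\epsilon h)$ satisfy \eqref{far}. For each limit as above, there is $\mu\in\R$ such that $U=\mu\,X\cdot N$ and $f(j\pi)=\mu j\pi$ for all $j\in\mathbb Z$.
\end{lem}

\begin{proof}
We check the hypotheses of Lemma \ref{L1}, with a larger constant in place of $\Lambda$.

By \eqref{model}, the error $E=\Delta\tilde u_k+2\tilde u_k-\cN(\tilde u_k)$ satisfies $|\nabla^jE|\le C_j\epsilon h^{-1-j}e^{-c\rho/h}$. By \eqref{graph},
$$\Delta v_k+2v_k=\mathcal Lv_k-E/(\epsilon h),$$
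where $\mathcal L$ is the mean of the linearizations of $\cN$ between $\tilde u_k$ and $u_k$. On a disc of radius $\rho/4$, rescaled to unit size, the coefficients of $\mathcal L$ and their derivatives are $O(h^2/\rho^2)$. Since $|v_k|\le C$ by \eqref{eps}, the Schauder estimates give (a).

In the tube, $\Sigma$ is a normal graph over $M$, of size $O(\epsilon)$ in $C^2$ after dilation. Both surfaces are uniformly transverse to the boundary of the tube. Correcting the graph map near this boundary, we get (b).

For (c), we may assume that $t_n=t^i$ with $i$ even, since this only shifts $z$ by a bounded amount. Let $Y$ be the normal velocity of the family $\cS(\beta)$ at $\beta=\pi/4$. It is a Jacobi field. By \eqref{wing} and $\sigma'(\pi/4)=-2$, on the $k$-th wing
$$Y=(-1)^{k+1}(r-2)N_\theta+O(e^{-cr}).$$
So $U-aY-fN_z$ is bounded, and Proposition \ref{P3} gives
$$U=aY+\mu\,X\cdot N+w\cdot N.$$
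The local bounds on $U$ are uniform, hence so are the bounds on $\mu$ and $w$. The wings of $\cS$ are exponentially close to $\cP(\pi/4)$. The limit of $v_k$ is therefore
$$V_k=\frac{U-\tilde U}{N_\theta}=w\cdot\nu_k-2a(-1)^{k+1}+O\big((1+|z|)e^{-cr}\big),$$
with the same bound for the $r$-derivative of the remainder. This is (c), with $\gamma=-4a$.

Lemma \ref{L1} now gives $a=0$ and \eqref{far}, and shows that $w$ is vertical. At the points $(0,0,j\pi)$ the normal is vertical, so \eqref{axis} reads $\mu j\pi+w_z=f(j\pi)$. As $f(0)=0$, we get $w=0$.
\end{proof}

To conclude, we use the flux once more. Write \eqref{flux} for $\Sigma$ and for $\xi^i$, with $t_*=t^i$, and subtract. By (a) and \eqref{model}, the vectors $P_k$ of the two surfaces differ by $O(\epsilon h/\rho)$ on the support of the integrand. The last terms thus differ by $O(\epsilon/R)$. The second terms are equal.

The difference of the first terms, divided by $\epsilon$, converges to the derivative of $J_R$ at $\cS$ for the normal velocity $U$. Since $U=\mu X\cdot N$, this derivative is $\mu\,\partial_\lambda J_R(\lambda\cS)$ at $\lambda=1$. Letting $R\to\infty$ and using Proposition \ref{P2}, we obtain
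$$\frac{T(\Sigma)-T(\xi)}{\epsilon h}\to\mu\,\tau(\pi/4).$$
The left side does not depend on $i$. So, after restricting to a subsequence along which it converges, $\mu$ is the same for all choices of $(i_n)$. By Lemma \ref{L3},
$$\frac{\phi_{j+1}-\phi_j}{\epsilon h}\to\mu\pi\quad\text{uniformly in }j.$$
The sum of these $2m$ numbers is zero. Hence $\mu=0$ and $\delta=o(\epsilon)$.

We also have $\alpha=o(\epsilon)$, so $U=\tilde U=0$ for every limit. Therefore $\dist(\cdot,M)=o(\epsilon h)$ on $\Sigma\cap\{\rho\le Rh\}$ for each $R$, and by \eqref{far} on all of $\Sigma$. The three terms of \eqref{eps} are thus $o(\epsilon)$. This contradiction proves the theorem.
\end{proof}

\section{An extension to surfaces of large genus}

When the genus is large, a bound on the area can replace the hypothesis on the limit.

\begin{thm}\label{T2}
Let $\mathcal U$ be a neighborhood, in the varifold topology, of the set of great spheres of multiplicity two. There are $g_0$ and $\eta>0$ with the following property. Every closed connected orientable minimal surface of $\Sp^3$ with genus $g\ge g_0$ and area at most $8\pi+\eta$ either belongs to $\mathcal U$ or is congruent to $\xi_{g,1}$.
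\end{thm}

\begin{proof}
Otherwise there are surfaces $\Sigma_n\notin\mathcal U$, none of them a Lawson surface, with genus tending to infinity and $\limsup|\Sigma_n|\le8\pi$. By Proposition \ref{P1}, a subsequence converges to a sum of two great spheres. These are distinct because $\Sigma_n\notin\mathcal U$. This contradicts Theorem \ref{T1}.
\end{proof}

Both cases occur, since N.~Kapouleas \cite{Ka2} has constructed minimal surfaces converging to a double great sphere. In particular, the spheres in Theorem \ref{T1} must be distinct. R.~Kusner's conjecture \cite{Ku} predicts that $\xi_{g,1}$ has the least area among closed minimal surfaces of genus $g$. Theorem \ref{T2} shows that a counterexample of large genus would have to be close to a double great sphere. We do not treat that case here.

\end{document}
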